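\documentclass[reqno,centertags,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\F}{\mathbb F}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathfrak m}
\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\diag}{\mathrm{diag}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
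\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Weights in Serre's conjecture over CM fields]{Weights in Serre's conjecture for $\GL_2$ over CM fields: the ramified case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be a CM field, $p\geq 3$ a prime, and $\rbar:G_F\to\GL_2(\Fpbar)$ a modular representation. Under standard global hypotheses, we prove that the weights of $\rbar$ are exactly those predicted by Buzzard, Diamond, Jarvis, Schein and Gee, provided either that $\rbar$ has a suitable automorphic lift of weight zero, or that in one weight its cohomology lies in the expected range of degrees. The prime $p$ may be arbitrarily ramified, and $\rbar$ need be neither tame nor generic at $p$. The main step is local: for any $p$-adic field, the components of all the tame potentially Barsotti--Tate deformation rings of a residual representation are linked to one another through their special fibres.
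\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$, and let $p\geq 3$ be prime. For a finite place $v$ we write $\OO_v$ for the integers of $F_v$, $k_v$ for the residue field and $q_v$ for its order.

\begin{definition}
A \emph{Serre weight at $v|p$} is an irreducible $\Fpbar$-representation $\sigma_v$ of $\GL_2(k_v)$. It is \emph{Steinberg} if it has dimension $q_v$. A \emph{Serre weight} is a product $\sigma=\bigotimes_{v|p}\sigma_v$.
\end{definition}

The weight part of Serre's conjecture asks for the set $W(\rbar)$ of weights in which a given $\rbar:G_F\to\GL_2(\Fpbar)$ occurs in the cohomology of $\GL_2/F$. Over totally real fields an answer was proposed by Buzzard, Diamond and Jarvis \cite{BDJ} for unramified $p$, by Schein \cite{Schein} for ramified $p$ and tame $\rbar$, and by Gee \cite{Gee} in general. Under a Taylor--Wiles hypothesis it is now a theorem \cite{BLGG,GK,GLS,Newton}. The proofs construct automorphic lifts of prescribed type by soluble base change and descent. That method is not available over a CM field, where the classes one is looking for are often torsion.

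The closest earlier work over CM fields is that of Le and Le Hung \cite{LL}. They treat $\GL_n$ for all $n$, for $\rbar$ with an automorphic lift of weight zero. They assume that $p$ splits completely in $F$, and that $\rbar$ is tame and very generic at every place above $p$. The purpose of this paper is to remove all of these local assumptions when $n=2$.

The global strategy is that of \cite{LL}. It adapts to the prime $p$, as in \cite{LLLM}, the derived form \cite{ACC} of Taylor's Ihara avoidance. Patching attaches an Euler characteristic to each component of a local deformation ring, and these numbers can be compared whenever two special fibres share a reduced component. One therefore needs to know that such comparisons reach every component. In \cite{LL} this comes from explicit local models, which require genericity. We prove it for every $p$-adic field and every residual representation (Theorem \ref{linking}), without computing any of the deformation rings involved. The idea is to place the Kisin varieties of all tame types at once in one convex subset of a product of trees. Trees were used to study individual Kisin varieties by Hellmann \cite{Hellmann}, and we rely throughout on the stacks of Caraiani, Emerton, Gee and Savitt.

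In the next section we state the conjecture and our main result, Theorem \ref{main}. The third section proves the connectedness theorem. The fourth deduces a rigidity property of cycles and extends it to Steinberg weights. The fifth contains the global argument, and the last gives examples, in which the theorem produces torsion classes.

\section{The conjecture and the main theorem}
First we define modularity. Call a finite set $S$ of finite places of $F$ \emph{admissible} if it contains the places above $p$, is stable under complex conjugation, and has the following property: each rational prime lying below $S$ or ramified in $F$ either splits in an imaginary quadratic subfield of $F$, or has all its places in $S$. A \emph{level} is an admissible $S$ together with a neat open compact subgroup $U=\prod U_v\subset\GL_2(\widehat{\OO}_F)$ such that $U_v=\GL_2(\OO_v)$ for $v|p$ and for $v\notin S$.

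Let $X_U$ be the locally symmetric space of \cite{ACC}, and put
$$q_0=[F^+:\Q],\qquad l_0=2[F^+:\Q]-1 .$$
Cusp forms contribute to the cohomology of $X_U$ in the degrees $[q_0,q_0+l_0]$. If $\rbar$ is unramified outside $S$, let $\m$ be the maximal ideal of the Hecke algebra away from $S$ modulo which $X^2-T_vX+q_vS_v$ is the characteristic polynomial of $\rbar(\Frob_v)$. Frobenius elements are geometric, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$.

\begin{definition}
The representation $\rbar$ is \emph{modular of weight $\sigma$} if $H^*(X_U,\sigma^\vee)_\m\neq0$ at some level. We write $W(\rbar)$ for the set of such $\sigma$.
\end{definition}

Let $K/\Q_p$ be finite with residue field $k$, and let $\rhobar:G_K\to\GL_2(\Fpbar)$ be continuous. Write a weight of $\GL_2(k)$ as $\sigma=\bigotimes_{j}\det^{t_j}\Sym^{s_j}$, where $j$ runs over the embeddings of $k$ in $\Fpbar$. A crystalline representation has \emph{Hodge type $\sigma$} if its Hodge--Tate weights are $\{-s_j-t_j,1-t_j\}$ at one embedding of $K$ above each $j$, and $\{0,1\}$ at the others. Let $W(\rhobar)$ be the set of $\sigma$ such that $\rhobar$ has a crystalline lift of Hodge type $\sigma$. By \cite{GLS} this set has an explicit description. For tame $\rhobar$ it is Schein's, after dualising both $\rhobar$ and $\sigma$.

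\begin{conjecture}\label{conj}
If $\rbar$ is irreducible and modular of some weight, then
$$W(\rbar)=\Big\{\bigotimes_{v|p}\sigma_v\ :\ \sigma_v\in W(\rbar|_{G_{F_v}})\text{ for all }v|p\Big\}.$$
\end{conjecture}

We work under two global hypotheses. They are those needed for local--global compatibility for torsion classes and for patching.
\begin{enumerate}
\item[(H1)] $F$ contains an imaginary quadratic field in which $p$ splits. For each place $w|p$ of $F^+$ there is another place $w'|p$ such that $\sum_{w''\neq w,w'}[F^+_{w''}:\Q_p]>\frac12[F^+:\Q]$, the sum being over places above $p$.
\item[(H2)] $\rbar$ is decomposed generic and $\rbar(G_{F(\zeta_p)})$ is enormous, in the sense of \cite{ACC}, and $\rbar(g)$ is scalar for some $g\in G_F\setminus G_{F(\zeta_p)}$.
\end{enumerate}
Any $p$-adic field occurs as $F_v$ for some $F$ satisfying (H1).

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}. Then Conjecture \ref{conj} holds for $\rbar$ in each of the following cases.
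\begin{enumerate}
\item[(a)] $\rbar$ is the reduction of the Galois representation of a regular algebraic cuspidal representation $\Pi$ of weight zero, such that:
\begin{itemize}
\item $\Pi_v$ has depth zero for all $v|p$;
\item $\Pi$ is unramified outside an admissible set $S$, and each $v\in S$ prime to $p$ satisfies $q_v^2\not\equiv1 \bmod p$ or $H^0(F_v,\mathrm{ad}\,\rbar(1))=0$.
\end{itemize}
\item[(b)] For one weight $\sigma$ and one level, $H^*(X_U,\sigma^\vee)_\m$ is non-zero and is concentrated in the degrees $[q_0,q_0+l_0]$.
\end{enumerate}
In both cases all the weights of $\rbar$ occur at a single level.
\end{theorem}

\begin{remark}
Case (b) needs no lift to characteristic zero. The vanishing conjecture of Calegari and Geraghty \cite[Conjecture B]{CG} predicts that it holds for every modular $\rbar$. So under (H1) and (H2) their conjecture implies Conjecture \ref{conj}. We do not prove the vanishing conjecture here. The condition away from $p$ in (a) differs from that of \cite{LL}, where $\Pi$ has Iwahori level.
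\end{remark}

\section{A connectedness theorem}
In this section and the next, $K/\Q_p$ has ramification index $e$, residue field of order $q=p^f$, degree $d=ef$ and uniformiser $\pi$. We fix $\rhobar:G_K\to\GL_2(\F)$. Here $\F$ is the residue field of a coefficient ring $\OO$ with uniformiser $\varpi$. We take $\OO$ large enough that all irreducible components considered are geometrically irreducible, and we extend scalars to $\Fpbar$ without comment.

Let $R^\square$ be the lifting ring of $\rhobar$. A \emph{branch} of an $\OO$-flat ring or scheme is an irreducible component of its special fibre. We use the following reduced $\OO$-flat quotients of $R^\square$. Each is zero or has pure dimension $5+d$.
\begin{itemize}
\item For a tame inertial type $\tau$, the ring $R^\tau$ of potentially crystalline lifts of type $\tau$ with all Hodge--Tate weights $\{0,1\}$. We write $\sigma(\tau)$ for the associated representation of $\GL_2(k)$, and $JH(\tau)$ for the set of constituents of its reduction.
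\item For a character $\chi$ of $k^\times$, the ring $R^{\rm st}_\chi$ of potentially semistable lifts with these Hodge--Tate weights and the scalar type attached to $\chi$.
\item For a Serre weight $\sigma$, the ring $R_\sigma$ of crystalline lifts of Hodge type $\sigma$. If $\sigma=\chi\circ\det$, which we abbreviate to $\chi$, we instead take $R_\sigma$ to be $R^\tau$ for the scalar type attached to $\chi$.
\end{itemize}
The reduction of $\sigma(\tau)$ is multiplicity free, and the union of the sets $JH(\tau)$ is the set of non-Steinberg weights.

The following theorem collects results of Caraiani, Emerton, Gee and Savitt. See \cite[\S\S4--5]{CEGS1} for (1), \cite{CEGS2,CEGS3} for (2) and (3), and \cite{CEGS3} and \cite[\S8.6]{EG} for (4).

\begin{theorem}\label{cegs}
\begin{enumerate}
\item The stack $\mathcal C^\tau$ of Breuil--Kisin modules with descent data of type $\tau$ pulls back to a normal, $\OO$-flat, projective $R^\tau$-scheme $\cG^\tau$, and $\cG^\tau[1/p]=\Spec R^\tau[1/p]$.
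\item The image of the special fibre of $\mathcal C^\tau$ in the stack of \'etale $\varphi$-modules is a reduced algebraic stack of finite type and pure dimension $d$. Its irreducible components are stacks $\cZ_\sigma$, for $\sigma\in JH(\tau)$, which depend only on $\sigma$ and are pairwise distinct. We have $\rhobar\in\cZ_\sigma$ if and only if $\sigma\in W(\rhobar)$.
\item In that case a quotient $\overline R_\sigma$ of $R^\square/\varpi$ is a versal ring of $\cZ_\sigma$ at $\rhobar$. In particular $\Spec\overline R_\sigma\to\cZ_\sigma$ is flat, and distinct $\Spec \overline R_\sigma$ have no common component. The ring $R^\tau/\varpi$ is generically reduced, and its components are those of the $\overline R_\sigma$ with $\sigma\in JH(\tau)\cap W(\rhobar)$. For non-Steinberg $\sigma$, the branches of $R_\sigma$ are the components of $\overline R_\sigma$.
\item The ring $R^{\rm st}_\chi/\varpi$ is generically reduced, and is non-zero if and only if $\chi\otimes\St\in W(\rhobar)$. If $\rhobar$ is tr\`es ramifi\'ee, then $W(\rhobar)$ consists of a single Steinberg weight.
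\end{enumerate}
\end{theorem}

A \emph{tame component} is an irreducible component of $\Spec R^\tau$ for some tame $\tau$. We write $\sim$ for the equivalence relation on tame components generated by having a common branch.

\begin{theorem}\label{linking}
For any $K$ and $\rhobar$, any two tame components are equivalent.
\end{theorem}

\subsection{Kisin varieties in a product of trees}
Let $M=\bigoplus_{j\in\Z/f\Z}M_j$ be the \'etale $\varphi$-module of $\rhobar$. Each $M_j$ is a plane over $\Fpbar((u))$, and $\varphi:M_j\to M_{j+1}$ is $\Fpbar$-linear and semilinear for $u\mapsto u^p$. Fix a basis of each $\bigwedge^2M_j$, and put $N=q^2-1$. A \emph{lattice} in $M_j$ is an $\Fpbar[[u^{1/N}]]$-module
$$\langle u^am,\ u^{a'}m'\rangle,\qquad (m,m')\text{ a basis of }M_j,\quad a,a'\in\tfrac1N\Z.$$
These are exactly the lattices in $M_j\otimes\Fpbar((u^{1/N}))$ stable under tame inertia. The \emph{exponents} of the lattice are the multiset $\{a,a'\}$ modulo $\Z$, and its \emph{volume} is $a+a'+\mathrm{val}(m\wedge m')$.

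An $\Fpbar$-point of the closed fibre of $\coprod_\tau\cG^\tau$ is a family of lattices $\M_j$ such that, for every $j$,
\begin{equation}\label{bk}
\begin{gathered}
\M_{j+1}\supset\langle\varphi\M_j\rangle,\quad\text{their volumes differ by }e,\\
\text{and they have the same exponents.}
\end{gathered}
\end{equation}
Indeed, the determinant condition of \cite[\S4.2]{CEGS1} says that each inertial eigenspace of the quotient has dimension $e$, and this is equivalent to the last two conditions. The exponents determine $\tau$.

Let $\mathcal T_j$ be the Bruhat--Tits tree of $M_j$, with edges of length one. A lattice determines the point with coordinate $a-a'$ in the apartment of $(m,m')$, and is determined by this point and its volume. The map $\varphi$ induces $\Phi:\mathcal T_j\to\mathcal T_{j+1}$. This map multiplies distances by $p$ and takes vertices to vertices. The edges at a vertex form a $\PP^1(\Fpbar)$, and $\Phi$ induces a projective linear isomorphism from the directions at a vertex $y$ to those at $\Phi y$.

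Call a vertex even if it is the class of an $\Fpbar[[u]]$-lattice of even volume. Let $h(w)\in[0,1]$ be the distance from a point $w$ to the nearest even vertex. A lattice with point $w$ and volume $V$ has exponents $\{(V\pm h(w))/2\}$. Put $h_e=h$ if $e$ is even and $h_e=1-h$ if $e$ is odd, and define
$$\Xi=\Big\{\xi\in\prod_j\mathcal T_j\ :\ \dist(\xi_j,\Phi\xi_{j-1})\leq e\text{ and }h(\Phi\xi_{j-1})=h_e(\xi_j)\text{ for all }j\Big\}.$$

\begin{lemma}\label{dictionary}
Passing from lattices to points is a bijection from the families satisfying \eqref{bk} to $\Xi$.
\end{lemma}
\begin{proof}
The map $\varphi$ changes a volume $V$ to $pV+\delta_j$, with $\delta_j\in\Z$. So the condition on volumes reads $pV_j+\delta_j=V_{j+1}+e$, and it has a unique solution.

Fix these volumes. In a common apartment, write $\M_{j+1}$ and $\langle\varphi\M_j\rangle$ as $(a,a')$ and $(b,b')$. Since $(b-a)+(b'-a')=e$, both summands are non-negative if and only if $|(b-b')-(a-a')|\leq e$. This is the condition on distances. By the formula for the exponents, they agree if and only if $h(\Phi\xi_j)=h_e(\xi_{j+1})$.

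Finally, let $\xi\in\Xi$. The multisets $A_j=\{(V_j\pm h(\xi_j))/2\}$ satisfy $pA_j=A_{j+1}$ modulo $\Z$. Thus $qA_j=A_j$, and so $A_j\subset\frac1N\Z$, as required.
\end{proof}

By Theorem \ref{cegs}(1), the connected components of the closed fibre of $\cG^\tau$ correspond bijectively to the irreducible components of $\Spec R^\tau$. Hence each $\xi\in\Xi$ determines a tame component $c(\xi)$, and every tame component arises in this way.

\subsection{Boxes and corners}
Divide each edge of each tree into $p$ closed \emph{segments} of equal length, so that $\Phi$ maps segments onto edges. A \emph{box} is a product $\omega=\prod\omega_j$ of segments. We write $\epsi_j$ for the edge containing $\omega_j$.

\begin{definition}
A \emph{corner} of $\omega$ is a choice, for each $j$, of an endpoint $y_j$ of $\epsi_j$ and an endpoint $z_j$ of $\Phi\omega_{j-1}$ such that
$$\dist(y_j,z_j)\leq e-1,\qquad \dist(y_j,z_j)\equiv e-1\bmod 2 .$$
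Put $r_j=\dist(\Phi y_j,z_{j+1})\in[0,p]$. The corner is \emph{regular} if every $r_j$ is positive.
\end{definition}

There is a unique isometry $\iota_j:\epsi_j\to\Phi\omega_{j-1}$ with $h\circ\iota_j=h_e$. The maps $\Phi^{-1}\iota_j$ are contractions, so there is a unique point $\xi=\xi(\omega)\in\omega$ with $\Phi\xi_{j-1}=\iota_j\xi_j$ for all $j$.

Suppose that $\omega$ has a corner, and put $\theta_j=\dist(\xi_j,y_j)$. By parity, $\iota_jy_j$ is the endpoint other than $z_j$, so $\dist(\Phi\xi_{j-1},z_j)=1-\theta_j$. The triangle inequality now shows that $\xi\in\Xi$, and we put $c(\omega)=c(\xi)$. The $\theta_j$ are the unique solution of
\begin{equation}\label{theta}
p\theta_j=r_j\pm(1-\theta_{j+1}),
\end{equation}
where the sign is $+$ if $z_{j+1}$ is the endpoint of $\Phi\omega_j$ nearer to $\Phi y_j$, and $-$ otherwise.

\begin{lemma}\label{regular}
If $\omega$ and $\omega'$ have a common regular corner, then $c(\omega)$ and $c(\omega')$ have a common branch.
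\end{lemma}
\begin{proof}
As $r_j>0$, the edge $\epsi_j$ is the one at $y_j$ containing $\Phi^{-1}z_{j+1}$, so it is the same for both boxes. Choose bases such that $y_j$ is the class of $\langle m_j,m_j'\rangle$ and the other endpoint of $\epsi_j$ is the class of $\langle um_j,m_j'\rangle$. Then $z_{j+1}$ is the class of $\langle u^{r_j}\varphi m_j,\varphi m_j'\rangle$. The corner condition says that $\varphi:M_j\to M_{j+1}$ has matrix
\begin{equation}\label{matrix}
u^{k_j}B_j\,\diag(1,u^{r_j}),\qquad k_j\in\Z,\quad B_j\in M_2(\Fpbar[[u]]),\quad \mathrm{val}\det B_j=e-1 .
\end{equation}
(For $e=1$, compare \cite{BBH}.)

Now vary the $B_j$, keeping $k_j$ and $r_j$ fixed. In the new $\varphi$-module, the box with the same coordinates as $\omega$ again has a corner. By \eqref{theta} and the equations for the volumes, the lattices $\langle u^{a_j}m_j,u^{a_j'}m_j'\rangle$ attached to it have the same $a_j,a_j'$ as before. So a family of matrices \eqref{matrix} over a reduced variety $A$ gives maps $A\to\mathcal C^\tau$ and $A\to\mathcal C^{\tau'}$, where $\tau,\tau'$ are the types of $\xi(\omega),\xi(\omega')$. Both lie over the same family of \'etale $\varphi$-modules.

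Consider first the family $A_0$ given by
$$B_j=\begin{pmatrix}\lambda_j&0\\0&\nu_ju^{e-1}\end{pmatrix}\begin{pmatrix}1&\beta_j\\0&1\end{pmatrix}.$$
Here $\beta_j$ is a polynomial of degree less than $e$, the scalars $\lambda_0\neq\nu_0$ are non-zero, and $\lambda_j=\nu_j=1$ for $j\neq0$. It is a family of extensions, of dimension $d+2$. We claim that the extension class, which is linear in $\beta$, vanishes only for $\beta=0$. Put $g_j=r_j+e-1$. A splitting is a solution $\alpha_j\in\Fpbar((u))$ of
$$\lambda_j\big(u^{r_j}\beta_j+\alpha_j(u^p)\big)=\nu_ju^{g_j}\alpha_{j+1}(u).$$
Comparing the poles of highest order shows that the $\alpha_j$ are power series. Since $r_j>0$, they have no constant term. Now compare the terms of degree greater than $g_j$, going once round $\Z/f\Z$. We find that, for a constant $H$ and all $n\geq1$, the coefficient of $u^n$ in $\alpha_0$ is $\lambda_0/\nu_0$ times that of $u^{(n+H)/q}$. An orbit of the contraction $n\mapsto(n+H)/q$ consists of integers only if it is constant. As $\lambda_0\neq\nu_0$, it follows that $\alpha_0=0$. Hence all the $\alpha_j$ and $\beta_j$ vanish, as claimed.

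For $\beta\neq0$ we thus have a non-split extension of two non-isomorphic modules of rank one. An isomorphism from it to another member of $A_0$ is determined by the two scalars by which it acts on the submodule and the quotient. So the general fibre of the map from $A_0$ to the stack of \'etale $\varphi$-modules has dimension two, and the image has dimension $d$.

Every $B_j$ as in \eqref{matrix} is a product $G_0DG_1\cdots DG_{e-1}$ with $D=\diag(1,u)$ and $G_i\in\GL_2(\Fpbar[[u]])$. Interpolating the $G_i$ linearly gives a family over an open subset $A\subset A_0\times\mathbb A^1$ which contains both $A_0$ and our original matrices. Since $A$ is irreducible, Theorem \ref{cegs}(2) shows that it dominates one $\cZ_\sigma$. Then $\sigma\in JH(\tau)\cap JH(\tau')$ and $\rhobar\in\cZ_\sigma$.

Let $\Gamma$ be an irreducible component of $A\times_{\cZ_\sigma}\Spec\overline R_\sigma$ through the point given by our original matrices. By flatness, its generic point lies over that of $A$. The map $A\to\cZ_\sigma$ is flat there, so $\Gamma$ dominates a component $b$ of $\Spec\overline R_\sigma$. Now $\Gamma$ maps to $\cG^\tau$, and its image contains the point $\xi(\omega)$. Hence $b\subset c(\omega)$. In the same way $b\subset c(\omega')$.
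\end{proof}

\begin{lemma}\label{corner}
If $\omega$ and $\omega'$ have any common corner, then $c(\omega)\sim c(\omega')$.
\end{lemma}
\begin{proof}
If $r_j=0$, then $\omega_j$ is a segment at $y_j$. We may replace it by any other segment at $y_j$ and keep the corner; call this a \emph{rotation} at $j$. A rotation does not change the equations \eqref{theta}. It therefore moves the lattice $\M_j$ by a constant change of basis in $\GL_2(\Fpbar)$ and fixes the other lattices. The resulting points lie in one connected family in the closed fibre of $\cG^\tau$. So rotations do not change $c(\omega)$.

We argue by induction on the number of $i$ for which $\Phi^{-1}z_i$ is a vertex. By Lemma \ref{regular} we may suppose that some $r_j$ is zero. After rotations, the two boxes have the same edges $\epsi_i$ for all $i$, and the same $\omega_j$. Write $y=y_{j+1}$ and $z=z_{j+1}$, and let $y'$ and $z'$ be the other endpoints of $\epsi_{j+1}$ and $\Phi\omega_j$. Rotate both boxes at $j$ as follows.
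\begin{itemize}
\item If $z\neq y$, arrange that $z'$ is nearer to $y$ than $z$ is. Then $\dist(y',z')\leq e-1$.
\item If $z=y$, arrange that $z'=y'$. This is clearly possible if $f>1$. If $f=1$, the rotation moves $y'$ too, and we use a fixed point of the automorphism that $\Phi$ induces on the $\PP^1$ of directions at $y$.
\end{itemize}
Replacing $(y,z)$ by $(y',z')$ preserves the parity of the distance, so it gives a new common corner. The point $\Phi^{-1}z$ is a vertex and $\Phi^{-1}z'$ is not, so the inductive hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linking}]
Put
$$\Omega=\Big\{w\in\prod_j\mathcal T_j\ :\ \dist(w_j,\Phi w_{j-1})<e\text{ for all }j\Big\}.$$
Distance in a tree is convex, and $\Phi$ is affine on geodesics. So $\Omega$ is convex, and hence connected.

A box meeting $\Omega$ has a corner. Indeed, the nearest endpoints of $\epsi_j$ and $\Phi\omega_{j-1}$ are at distance at most $e-1$. If the parity is wrong, the distance is at most $e-2$, and we may change one of them to the other endpoint of its edge.

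\emph{Step 1. If $\omega,\omega'$ contain a common point $w\in\Omega$, then $c(\omega)\sim c(\omega')$.} Changing one factor at a time, we may suppose that the boxes differ only in the factor $j$. Then $w_j$ is a common endpoint of $\omega_j$ and $\omega'_j$, so $\Phi w_j$ is a vertex. We use the following remark. If an edge contains a point at distance less than $e$ from a vertex $x$, then its endpoint whose distance from $x$ is congruent to $e-1$ modulo $2$ is at distance at most $e-1$.

If $w_j$ is not a vertex, the boxes have the same edges $\epsi_i$. Take $z_{j+1}=\Phi w_j$, and choose $y_{j+1}$ by the remark. At all other indices the two boxes give the same pair of edges. So they have a common corner.

If $w_j$ is a vertex and $f>1$, do the same at $j+1$. At $j$ take $y_j=w_j$, and choose $z_j$ by the remark. Again we get a common corner.

If $w_j$ is a vertex and $f=1$, there are two possibilities. If $\dist(w,\Phi w)\equiv e-1\bmod 2$, then $(w,\Phi w)$ is a common corner. If not, then $\iota w=\Phi w$ for both boxes, so $\xi(\omega)=w=\xi(\omega')$.

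With Lemma \ref{corner}, this proves Step 1. Every point sufficiently near $w$ lies in a box containing $w$. As $\Omega$ is connected, all boxes meeting $\Omega$ give equivalent components.

\emph{Step 2. Every $\xi\in\Xi$ is $\xi(\omega)$ for a box meeting $\Omega$.} If $\Phi\xi_j$ is a vertex, then so is $\xi_{j+1}$, by the condition on $h$. Going round $\Z/f\Z$, so is $\xi_j$. Hence in all cases $\Phi$ maps the directions at $\xi_j$ onto those at $\Phi\xi_j$.

For small $\delta>0$, choose $w_j$ at distance $\delta$ from $\xi_j$ such that $\Phi w_j$ lies on the geodesic from $\Phi\xi_j$ to $\xi_{j+1}$. If these two points coincide, use any direction. Then $\dist(w_{j+1},\Phi w_j)$ is at most $e-p\delta+\delta$ in the first case and $(p+1)\delta$ in the second. So $w\in\Omega$.

Let $\omega$ be the box containing $\xi$ and $w$. The function $h$ is injective on each edge, so the condition on $h$ gives $\iota_j\xi_j=\Phi\xi_{j-1}$. Thus $\xi=\xi(\omega)$, and the theorem follows.
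\end{proof}

\section{Rigidity of cycles}
Tame types do not see Steinberg weights. To reach those we keep track of a Hecke eigenvalue.

Let $\sigma$ be $\chi$ or $\chi\otimes\St$. Let $T$ and $S$ be the Hecke operators of $\diag(\pi,1)$ and $\diag(\pi,\pi)$ on the characteristic zero lift of $\sigma$, normalised to reduce to the usual generators of the Hecke algebra of $\sigma$. Let $t\in R_\sigma[1/p]$ be the function corresponding to $T^2/S$ under the local Langlands correspondence. It is a constant multiple of $(\mathrm{tr}\,\varphi^f)^2/\det\varphi^f$.

By weak admissibility, $t$ is integral at every closed point of the generic fibre, and it is a unit exactly at the ordinary points. There the lift is an extension of a character $\psi_2$ by a character $\psi_1$, whose restrictions to inertia depend only on $\sigma$, and
\begin{equation}\label{tformula}
t=\kappa\,\eta\,(1+\kappa'\eta^{-1})^2,\qquad \eta=(\psi_1/\psi_2)(\mathrm{Art}_K\,\pi),
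\end{equation}
for constants $\kappa\in\OO^\times$ and $\kappa'\in\varpi\OO$.

For a component $c$ of $\Spec R_\sigma$, let $\tilde c\subset\Spec R^\square[t]$ be the closure of the graph of $t$. It is finite over $c$, so it is the spectrum of a local domain. Call $c$ \emph{ordinary} if $t$ is a unit on $\tilde c$. Square brackets will denote cycles.

\begin{definition}\label{system}
A \emph{system of cycles} for $\rhobar$ assigns to each Serre weight $\sigma$ an integral combination $Z(\sigma)$ of the branches of $R_\sigma$, subject to two conditions.
\begin{enumerate}
\item For each tame $\tau$ there are integers $\mu(c)$, indexed by the components of $\Spec R^\tau$, with $\sum_{\sigma\in JH(\tau)}Z(\sigma)=\sum_c\mu(c)[c/\varpi]$.
\item For $\sigma=\chi$ and $\sigma=\chi\otimes\St$, the cycle $Z(\sigma)$ is the pushforward of a cycle $\tilde Z(\sigma)=\sum_c\mu_\sigma(c)[\tilde c/\varpi]$, where $c$ runs over the components of $\Spec R_\sigma$ and $\mu_\sigma(c)\in\Z$. The difference $\tilde Z(\chi\otimes\St)-\tilde Z(\chi)$ is supported on $t=1$.
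\end{enumerate}
\end{definition}

No positivity is assumed.

\begin{lemma}\label{steinberg}
Let $Z$ be a system of cycles, and suppose that $\rhobar$ is not tr\`es ramifi\'ee. Then $Z(\chi)\neq0$ if and only if $Z(\chi\otimes\St)\neq0$.
\end{lemma}
\begin{proof}
After twisting, $\chi=1$. The restrictions of $\psi_1,\psi_2$ to inertia have the same reductions for $\sigma=1$ and for $\sigma=\St$. Let $\gamma=(\chi_1,\chi_2)$ be a pair of mod $p$ characters with these restrictions, such that $\rhobar$ is an extension of $\chi_2$ by $\chi_1$. Let $Y_\sigma(\gamma)\subset\PP^1_{R^\square}$ parametrise lifts with a stable line, for which the characters $\psi_i$ lift the $\chi_i$ and have the prescribed restrictions to inertia. The special fibre $\overline Y(\gamma)$ does not depend on $\sigma$. The closed fibre is a point or $\PP^1$.

We first describe $Y_\St(\gamma)$. The pairs $(\psi_1,\psi_2)$ are parametrised by $\Lambda=\OO[[s_0,s]]$, where $s$ parametrises their ratio. Suppose that $\chi_1/\chi_2\neq\overline\epsilon$. Then the cocycles form a free $\Lambda$-module of rank $d+1$, so $Y_\St(\gamma)$ is formally smooth over $\Lambda$.

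Suppose instead that $\chi_1/\chi_2=\overline\epsilon$. Since $\psi_1/\psi_2\neq\epsilon$ on inertia, local duality gives $H^2(K,\Lambda(\psi_1/\psi_2))=\Lambda/(s,\varpi^n)$ for some $n\geq1$ and a suitable choice of $s$. By the Euler characteristic formula, the cocycles with values in any Artinian $\Lambda$-algebra are the kernel of one linear form in $d+2$ variables, whose coefficients generate $(s,\varpi^n)$. So the completed local rings of $Y_\St(\gamma)$ are completions of
$$\Lambda[x_0,x_1,\dots,x_{d+2}]/(sx_1+\varpi^nx_2),$$
where $x_0$ is the coordinate on $\PP^1$. The function $x_1$ vanishes at a closed point if and only if the residual class lifts to $\F[s]/(s^2)$. This means that its cup product with an unramified class is zero, that is, that it is peu ramifi\'e. By hypothesis this is the case.

In both cases $Y_\St(\gamma)$ is normal, connected and $\OO$-flat of dimension $5+d$. Its points in characteristic zero are crystalline, since $\psi_1/\psi_2$ has negative Hodge--Tate weights, not all equal to $-1$. So its image is a component $c(\gamma)$ of $\Spec R_\St$. These are all the ordinary components of $\Spec R_\St$, because they cover the ordinary points.

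The scheme $\overline Y(\gamma)$ has one component on which $s$ is non-constant. When $\chi_1/\chi_2=\overline\epsilon$ it has a second component, $s=0$. Call their images in $\Spec R^\square$ respectively $b'(\gamma)$ and $b''(\gamma)$. The split locus has dimension at most $4$, so the extension is non-split at the generic points. Hence these images have dimension $4+d$, and each determines $\gamma$. By \eqref{tformula}, $t$ is non-constant over $b'(\gamma)$. For $\sigma=1$ or $\St$, every branch of an ordinary $\tilde c$ is the graph of $t$ over some $b'(\gamma)$ or $b''(\gamma)$.

The set $b''(\gamma)$ is not a branch of $R_1$. Indeed, it has an $\F[[x]]$-point obtained by adding $x$ times a tr\`es ramifi\'e cocycle to that of $\rhobar$. By Fontaine's ramification bound \cite{Fontaine}, the reduction of this point modulo $x^2$ does not come from a finite flat group scheme.

If a branch of $\tilde c$ lies in $t=1$, then $c$ is ordinary. It follows that $\tilde Z(1)$ has no component in $t=1$, and that
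$$Z(\St)=Z(1)+\sum_\gamma n_\gamma\,\mu_\St(c(\gamma))\,[b''(\gamma)]$$
for certain integers $n_\gamma\geq0$. As no $b''(\gamma)$ occurs in $Z(1)$, we see that $Z(1)\neq0$ implies $Z(\St)\neq0$.

Conversely, suppose that $Z(1)=0$. Since $R_1/\varpi$ is generically reduced, all the $\mu_1(c)$ vanish. So $\tilde Z(\St)$ is supported on $t=1$. The graph of $t$ over $b'(\gamma)$ does not lie in $t=1$, and it is a branch of $\tilde c$ only for $c=c(\gamma)$. Therefore $\mu_\St(c(\gamma))=0$ for all $\gamma$, and $Z(\St)=0$.
\end{proof}

\begin{proposition}\label{rigid}
If $Z$ is a non-zero system of cycles for $\rhobar$, then $Z(\sigma)\neq0$ for every $\sigma\in W(\rhobar)$.
\end{proposition}
\begin{proof}
We have $Z(\sigma)=0$ for $\sigma\notin W(\rhobar)$. So by Theorem \ref{cegs}(4) we may suppose that $\rhobar$ is not tr\`es ramifi\'ee.

Let $b$ be a branch of a component $c$ of $\Spec R^\tau$. By Theorem \ref{cegs}(3), it lies on no other component of $\Spec R^\tau$, has multiplicity one in $[c/\varpi]$, and is a branch of $R_\sigma$ for a unique non-Steinberg $\sigma$. So $\mu(c)$ is the coefficient of $b$ in $Z(\sigma)$, which depends only on $b$. By Theorem \ref{linking}, all the $\mu(c)$ equal one integer $\mu$. Hence for every non-Steinberg $\sigma$, the cycle $Z(\sigma)$ is $\mu$ times the sum of the branches of $R_\sigma$.

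If $\mu=0$, then $Z=0$ by Lemma \ref{steinberg}. So $\mu\neq0$, which proves the claim for non-Steinberg weights.

Finally, let $\chi\otimes\St\in W(\rhobar)$. By Theorem \ref{cegs}(4), $R^{\rm st}_\chi$ has a point in characteristic zero. If it is potentially crystalline, then $\chi\in W(\rhobar)$. If not, then $\rhobar$ is an extension of two characters with ratio $\overline\epsilon$. This extension is peu ramifi\'ee, so Kummer theory gives a potentially crystalline lift of the same type, and again $\chi\in W(\rhobar)$. Now apply Lemma \ref{steinberg}.
\end{proof}

\section{Proof of the main theorem}
Assume (H1) and (H2), and fix a level. For $v|p$ we consider $U_v$-stable $\OO$-lattices $L_v$ of three kinds, each with a quotient $R(L_v)$ of the lifting ring $R_v^\square$:
\begin{itemize}
\item a lattice in $\sigma(\tau)^\vee$, with the ring $R^\tau$;
\item a lattice in the characteristic zero representation $(\chi\otimes\St)^\vee$ of $\GL_2(k_v)$, with the ring $R^{\rm st}_\chi$;
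\item the lattice $L_{\sigma_v}$ with reduction $\sigma_v^\vee$, with the ring $R_{\sigma_v}$. It is a tensor product of twisted symmetric powers, or a Teichm\"uller character if $\sigma_v$ has dimension one.
\end{itemize}
Call $L=\bigotimes_{v|p}L_v$ a \emph{standard lattice}. We need the following result of Hevesi \cite{Hevesi} on the Galois representations constructed by Scholze \cite{Scholze}. It extends results of \cite{ACC,CN}.

\begin{theorem}\label{lgc}
Let $L$ be a standard lattice. Let $\T$ be the algebra of endomorphisms of $R\Gamma(X_U,L)_\m$ generated by the Hecke operators away from $S$ and by the Bernstein centre operators at the places $v|p$ which are integral both on $L_v$ and in $R(L_v)$. There is a nilpotent ideal $I\subset\T$, of exponent bounded in terms of $[F:\Q]$, and a lift $G_{F,S}\to\GL_2(\T/I)$ of $\rbar$ with the expected Frobenius polynomials. For each $v|p$, the resulting map $R_v^\square\to\T/I$ factors through $R(L_v)$. It takes the function attached to a Bernstein centre operator by the local Langlands correspondence to that operator.
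\end{theorem}

The next proposition is the usual output of the Calegari--Geraghty method, as in \cite[\S\S6.4--6.5]{ACC} and \cite{LL}. A \emph{coefficient module} is a standard lattice or a subquotient of the reduction of one.

\begin{proposition}\label{patch}
There is a power series ring $S_\infty$ over $\OO$, with augmentation ideal $\mathfrak a$, and an $S_\infty$-algebra $R_\infty$ which is a power series ring over $\widehat\bigotimes_{v\in S}R_v^\square$. For each coefficient module $L$ there is a perfect complex $C(L)$ over $S_\infty$, or over $S_\infty/\varpi$ if $\varpi L=0$. A finite commutative $S_\infty$-algebra $\T(L)$ of Hecke operators acts faithfully on $H^*(C(L))$, and there is a surjection $R_\infty\to\T(L)^{\rm red}$. These have the following properties.
\begin{enumerate}
\item $C(L)\otimes^{\mathbb L}_{S_\infty}S_\infty/\mathfrak a\simeq R\Gamma(X_U,L)_\m$.
\item Short exact sequences of coefficient modules give long exact sequences of cohomology, compatibly with the Hecke operators and the maps from $R_\infty$.
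\item If $L$ is a standard lattice, then $\Spec\T(L)^{\rm red}$ lies in $\Spec R_\infty(L)$, where $R_\infty(L)$ is obtained by replacing $R_v^\square$ by $R(L_v)$ for all $v|p$. This ring is zero or $\OO$-flat of pure dimension $D=\dim S_\infty-l_0$.
\item Suppose also that $L_v=L_{\sigma_v}$ with $\sigma_v=\chi$ or $\chi\otimes\St$. Then $t=T^2/S$ acts on $H^*(C(L))$ and on $H^*(C(L/\varpi))$. The generic fibre of the support of the former in $\Spec R_\infty[t]$ lies in the graph of the function $t$. If the other factors of $L$ are fixed, the modules $H^*(C(L/\varpi))$ for these two weights become isomorphic on inverting $t-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Hypothesis (H2) provides sets $Q_n$ of Taylor--Wiles primes as in \cite[\S6.2]{ACC}, with groups $\Delta_n$ of diamond operators. It also provides surjections from $R_\infty$ onto the framed global deformation rings. We fix these choices for all $L$ at once.

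As in \cite[\S6.5]{ACC}, the localised cohomology at level $U_1(Q_n)$ is a perfect complex over $\OO[\Delta_n]$, whose derived coinvariants are $R\Gamma(X_U,L)_\m$. That argument takes place at the primes of $Q_n$, so it applies to any $L$. Add the framing variables, reduce modulo an open ideal of $S_\infty$, take the limit along a fixed non-principal ultrafilter on $n$, and pass to the inverse limit over open ideals \cite[\S6.4]{ACC}, \cite[\S2]{GN}. This gives $C(L)$ and (1). Any sequence of $\Delta_n$-equivariant maps passes to the limit. The groups in the inverse systems are finite, so exactness is preserved, which gives the long exact sequences.

The nilpotence exponents in Theorem \ref{lgc} do not depend on $n$. Nor do those in \cite[Theorem 3.1.1]{ACC}, which gives the compatibility with the diamond operators. So for standard lattices we obtain the $S_\infty$-algebra maps $R_\infty\to\T(L)^{\rm red}$, and the assertions on supports in (3) and (4). Every Serre weight is the reduction of a standard lattice, so the long exact sequences give such maps for all coefficient modules. They are compatible because the global deformation rings are topologically generated by traces of Frobenius. For $v\nmid p$ the ring $R_v^\square$ is $\OO$-flat of pure dimension $5$ \cite{Shotton2}, and the count of dimensions is then that of \cite[\S6.5]{ACC}.

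Finally, there are maps in both directions between the compact inductions of $\chi$ and $\chi\otimes\St$ to $\GL_2(F_v)$, commuting with $T$ and $S$, whose composites are $T^2-S$; see \cite{BL} and \cite[\S6]{Herzig}. They induce maps on mod $\varpi$ cohomology at every level $U_1(Q_n)$, commuting with all operators away from $v$. This gives the last assertion.
\end{proof}

For a coefficient module $L$, define a cycle on $\Spec R_\infty$ by
$$Z_\infty(L)=\sum_i(-1)^i\sum_{\mathfrak p}\mathrm{length}_{\T(L)_{\mathfrak p}}\big(H^i(C(L))_{\mathfrak p}\big)\,[\mathfrak p].$$
Here $\mathfrak p$ runs over the primes of dimension $D$ if $L$ is a lattice, and of dimension $D-1$ if $\varpi L=0$. By (2) and (3), the lengths are finite and $Z_\infty$ is additive on modules killed by $\varpi$. For a standard lattice $L$, the formula for Herbrand quotients \cite[Lemma A.2.7]{Fulton} gives
\begin{equation}\label{special}
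Z_\infty(L)=\sum_c\mu(c)[c]\quad\Longrightarrow\quad Z_\infty(L/\varpi)=\sum_c\mu(c)[c/\varpi].
\end{equation}
The same holds on $\Spec R_\infty[t]$ in the situation of (4).

\begin{lemma}\label{spread}
If $Z_\infty(\sigma^\vee)\neq0$ for one Serre weight $\sigma$, then the same holds for every $\sigma$ with $\sigma_v\in W(\rbar|_{G_{F_v}})$ for all $v|p$.
\end{lemma}
\begin{proof}
It suffices to change the weight at one place $v$. Fix the weights $\sigma_w$ for $w\neq v$, and put $L^v=\bigotimes_{w\neq v}L_{\sigma_w}$. Write $R_\infty(L_v\otimes L^v)=R(L_v)\widehat\otimes R'$. The components of this ring are products of components of the factors, and likewise for branches \cite[Lemma 3.3]{BLGHT}.

Choose a branch $b$ of $R'$ which occurs in the given non-zero cycle. For each weight $\sigma'_v$, let $Z(\sigma'_v)$ be the coefficient of $b$ in $Z_\infty(\sigma_v'^\vee\otimes L^v)$. By Proposition \ref{patch}(3), this is a combination of branches of $R_{\sigma_v'}$. Condition (1) of Definition \ref{system} follows from additivity and \eqref{special}, applied to a lattice in $\sigma(\tau)^\vee$. Condition (2) follows from Proposition \ref{patch}(4) and \eqref{special} on $\Spec R_\infty[t]$. So $Z$ is a non-zero system of cycles for $\rbar|_{G_{F_v}}$, and Proposition \ref{rigid} applies.
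\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\rbar$ is modular of weight $\sigma$. Then the localised cohomology of $\bigotimes L_{\sigma_v}$ is non-zero. By Theorem \ref{lgc} each $R_{\sigma_v}$ is non-zero, so $\sigma_v\in W(\rbar|_{G_{F_v}})$.

For the converse, note that $Z_\infty(\sigma^\vee)\neq0$ implies $H^*(X_U,\sigma^\vee)_\m\neq0$, by Proposition \ref{patch}(1) and Nakayama's lemma. By Lemma \ref{spread} it is therefore enough to find one weight with non-zero cycle. We use \cite[Lemma 6.2]{CG}. It says that a non-zero perfect complex over a regular local ring, with terms in the degrees $[q_0,q_0+l_0]$, has support of codimension at most $l_0$. If equality holds, its cohomology lies in the single degree $q_0+l_0$.

In case (b), apply this to $C(\sigma^\vee)$ over $S_\infty/\varpi$. Its minimal model lies in the required degrees by Proposition \ref{patch}(1), and its support has codimension at least $l_0$ by (3). So the cohomology lies in one degree and has dimension $D-1$. Hence $Z_\infty(\sigma^\vee)\neq0$.

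In case (a), choose $U$ so that $\Pi$ has invariants under it away from $p$. To make $U$ neat we add auxiliary places as in \cite[\S6.5]{ACC}, using the scalar element of (H2). The local rings used at these places are formally smooth.

For $v|p$, the generic depth zero representation $\Pi_v$ contains some $\sigma(\tau)$ with $\tau$ tame, or some $\chi\otimes\St$. Let $L$ be the corresponding standard lattice. By \cite[Theorem 2.4.10]{ACC}, $H^*(X_U,L)_\m[1/p]$ is non-zero and lies in the degrees $[q_0,q_0+l_0]$. Apply the lemma of \cite{CG} to the localisation of $C(L)$ at $\mathfrak a$. It shows that some component of $\Spec R_\infty(L)$ has non-zero coefficient in $Z_\infty(L)$.

The ring $R_\infty(L)/\varpi$ is generically reduced. At $v|p$ this follows from Theorem \ref{cegs}(3) and (4). At the other places of $S$, our hypothesis implies that $R_v^\square$ is formally smooth over $\OO$ or over $\OO[[x,y]]/(xy)$; see \cite{Shotton1}. So distinct components of $\Spec R_\infty(L)$ have no common branch, and \eqref{special} gives $Z_\infty(L/\varpi)\neq0$. By additivity, some constituent of $L/\varpi$ has non-zero cycle.
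\end{proof}

\section{Examples}
Let $p=7$ and $F=\Q(\sqrt{-3},\sqrt2,\sqrt7,\sqrt{11},\sqrt{15})$. The prime $7$ splits in $\Q(\sqrt{-3})$, and $F^+$ has eight places above $7$, each of degree two. So (H1) holds. There are sixteen places $v|7$ of $F$, each with $F_v=\Q_7(\sqrt7)$. Thus $e=2$ and $f=1$.

Let $E=X_0(15)$, and let $\rbar$ be the restriction of $E[7]^\vee$ to $G_F$. The curve $E$ is semistable and has no rational $7$-isogeny, so $G_\Q$ acts on $E[7]$ through all of $\GL_2(\F_7)$. The field $F$ is multiquadratic and does not contain $\sqrt{-7}$, so it is linearly disjoint from $\Q(E[7])$. Hence $\rbar(G_{F(\zeta_7)})=\mathrm{SL}_2(\F_7)$, which is enormous. There are primes which split completely in $F$ and whose Frobenius acts by the scalar $2$. These give the other two conditions of (H2).

Let $\Pi$ be the base change to $F$ of the newform of level $15$, and let $S$ consist of the places above $2,3,5,7$ and $11$. For $v\in S$ prime to $7$, the number $q_v$ is congruent to $2$, $3$, $4$ or $5$ modulo $7$. So Theorem \ref{main}(a) applies.

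The curve $E$ is supersingular at $7$. The inertia group of $F_v$ therefore acts on $E[7]$ by $\psi^2\oplus\psi^{14}$, where $\psi$ is a fundamental character of level two of $F_v$. By Schein's recipe, $\det^w\Sym^{k-2}$ is predicted when, for some $\delta\in\{0,1\}$,
$$8w+(k-1+\delta)+7(1-\delta)\equiv 2\text{ or }14\pmod{48}.$$
The solutions are as follows. All four weights are self-dual.
\begin{center}
\begin{tabular}{|c|c|c|l|}\hline
$\delta$&$k$&$w$&weight\\ \hline\hline
$1$&$2$&$0$&$1$\\ \hline
$1$&$6$&$1$&$\det\otimes\Sym^4$\\ \hline
$0$&$4$&$5$&$\det^5\otimes\Sym^2$\\ \hline
$0$&$8$&$0$&$\St$\\ \hline
\end{tabular}
\end{center}
So $\rbar$ is modular of exactly $4^{16}$ weights.

Suppose that $\sigma$ is one of them, and that $\sigma_v$ and $\sigma_{v^c}$ have different dimensions for some $v$, where $c$ is complex conjugation. Then $L=\bigotimes L_{\sigma_v}$ is not conjugate self-dual up to twist, so it has no cuspidal cohomology. Hence $H^*(X_U,L)_\m$ is a non-zero finite group. This applies to all but $4^8$ of the weights of $\rbar$.

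\begin{thebibliography}{BLGHT}
\bibitem[ACC+]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor and J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem[BLGG]{BLGG} T. Barnet-Lamb, T. Gee and D. Geraghty, \emph{Serre weights for rank two unitary groups}, Math. Ann. 356 (2013).
\bibitem[BLGHT]{BLGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).
\bibitem[BL]{BL} L. Barthel and R. Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. 75 (1994).
\bibitem[BBH+]{BBH} R. Bellovin, N. Borade, A. Hilado, K. Kansal, H. Lee, B. Levin, D. Savitt and H. Wiersema, \emph{Irregular loci in the Emerton--Gee stack for $\GL_2$}, arXiv:2309.13665.
\bibitem[BDJ]{BDJ} K. Buzzard, F. Diamond and F. Jarvis, \emph{On Serre's conjecture for mod $\ell$ Galois representations over totally real fields}, Duke Math. J. 155 (2010).
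\bibitem[CG]{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[CEGS1]{CEGS1} A. Caraiani, M. Emerton, T. Gee and D. Savitt, \emph{Local geometry of moduli stacks of two-dimensional Galois representations}, arXiv:2207.14337.
\bibitem[CEGS2]{CEGS2} \bysame, \emph{Components of moduli stacks of two-dimensional Galois representations}, arXiv:2207.05237.
\bibitem[CEGS3]{CEGS3} \bysame, \emph{The geometric Breuil--M\'ezard conjecture for two-dimensional potentially Barsotti--Tate Galois representations}, arXiv:2207.05235.
\bibitem[CN]{CN} A. Caraiani and J. Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.
\bibitem[EG]{EG} M. Emerton and T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215 (2023).
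\bibitem[Fon]{Fontaine} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. 81 (1985).
\bibitem[Ful]{Fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Gee]{Gee} T. Gee, \emph{Automorphic lifts of prescribed types}, Math. Ann. 350 (2011).
\bibitem[GK]{GK} T. Gee and M. Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).
\bibitem[GLS]{GLS} T. Gee, T. Liu and D. Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).
\bibitem[GN]{GN} T. Gee and J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[Hel]{Hellmann} E. Hellmann, \emph{Connectedness of Kisin varieties for $\GL_2$}, arXiv:1008.3071.
\bibitem[Her]{Herzig} F. Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. 186 (2011).
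\bibitem[Hev]{Hevesi} B. Hevesi, \emph{Ordinary parts and local-global compatibility at $\ell=p$}, arXiv:2311.13514.
\bibitem[LL]{LL} D. Le and B. Le Hung, \emph{The weight part of Serre's conjecture over CM fields}, arXiv:2501.02382.
\bibitem[LLLM]{LLLM} D. Le, B. Le Hung, B. Levin and S. Morra, \emph{Extremal weights and a tameness criterion for mod $p$ Galois representations}, arXiv:2206.06442.
\bibitem[New]{Newton} J. Newton, \emph{Serre weights and Shimura curves}, Proc. London Math. Soc. 108 (2014).
\bibitem[Sche]{Schein} M. Schein, \emph{Weights in Serre's conjecture for Hilbert modular forms: the ramified case}, Israel J. Math. 166 (2008).
\bibitem[Scho]{Scholze} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Sho1]{Shotton1} J. Shotton, \emph{Local deformation rings for $\GL_2$ and a Breuil--M\'ezard conjecture when $\ell\neq p$}, Algebra Number Theory 10 (2016).
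\bibitem[Sho2]{Shotton2} \bysame, \emph{The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. 167 (2018).
\end{thebibliography}
\end{document}
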